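\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defini}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\Fn}{\mathfrak n}
\newcommand{\Fr}{\mathfrak r}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Ec}{\mathcal E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}

\title{Equidistribution of the irreducible components\\ of special loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

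\begin{document}
\maketitle

\section{Introduction}

Let $S=\Gamma\backslash X$ be a connected Shimura variety. Here $X$ is the
Hermitian symmetric domain of an adjoint $\QQ$-group $\bG$, and $\Gamma$ is a
torsion-free arithmetic subgroup of $G=\bG(\RR)^+$. Fix an invariant K\"ahler
form $\omega$. An irreducible variety $W$ which is finite over $S$ carries a
probability measure $\mu_W$ proportional to $\omega^{\dim W}$. Clozel and Ullmo
\cite[Th.~1.2]{CU} proved that every sequence of strongly special subvarieties
has a subsequence which is contained and equidistributed in a strongly special
subvariety. The essential case is that of a \emph{strict} sequence $(Z_n)$,
meaning that no proper special subvariety contains infinitely many $Z_n$. Then
$\mu_{Z_n}\to\mu_S$.

In this text $S$ is replaced by an arbitrary variety $Y$ with a morphism
$f:Y\to S$. The special subvarieties of $Y$ are the irreducible components of
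the sets $f^{-1}(Z)$, with $Z$ special. We ask whether they equidistribute in
$Y$ \emph{one at a time}.

The theorem of \cite{CU} has been extended to non-factor subvarieties by Ullmo
\cite{Ul}, and sequences of weakly special subvarieties are studied in
\cite{RU}. Rates of convergence are given in \cite{EMV,ELMW}. These results
concern homogeneous sets. Koziarz and Maubon \cite{KM} passed from measures to
currents. Tayou \cite{Ta} and Tayou and Tholozan \cite{TT} proved that the
\emph{whole} transverse part of $f^{-1}(Z_n)$ equidistributes. This leaves open
that each component stays in its own small region of $Y$. The components are
not homogeneous, and the monodromy of $Y$ may have infinite index in $\Gamma$,
so Ratner's theorems do not apply to them.

Let us describe the subvarieties $Z$ that we allow. A special subvariety is the
image of an orbit in $X$ of a connected semisimple group $H\subset G$ without
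compact factors. We call it \emph{rigid} if the centralizer of $H$ is compact.
Strongly special subvarieties are rigid, and so are all positive-dimensional
special subvarieties of ball quotients. The orbit is then a translate of one of
finitely many subdomains $D\subset X$, the \emph{type} of $Z$. Averaging the
translates of $D$ gives an invariant positive form $\Omega$ on $X$, the
pull-push form of \cite{TT}. For a quotient $p$ of $\bG$ we also write $p$ for
the corresponding projection of $X$. Our main result is the following.

\begin{teo}\label{t1}
Let $Y$ be an irreducible variety and $f:Y\to S$ a morphism, generically finite
onto a Hodge generic subvariety. Let $(Z_n)$ be a strict sequence of rigid
special subvarieties of type $D\ne X$. Put $d=\dim Y+\dim D-\dim X$, and assume
that
\[
\dim p(Y)+\dim p(D)>\dim p(X)\quad\text{for every nontrivial $\QQ$-quotient $p$
of $\bG$.}\tag{$*$}
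\]
(If $\bG$ is $\QQ$-simple, this says $d\geq1$.) Let $\Wc_n$ be the set of
$d$-dimensional irreducible components of $f^{-1}(Z_n)$, and let $\alpha$ be a
continuous real $2d$-form on $Y$ with compact support. Then $f^*\Omega\neq0$
almost everywhere, and
\begin{align*}
\textup{a)}\quad&\frac1{\vol Z_n}\sum_{W\in\Wc_n}\int_W\alpha\longrightarrow
\int_Y\alpha\wedge f^*\Omega\,;\\
\textup{b)}\quad&\frac1{\vol Z_n}\sum_{W\in\Wc_n}\Big|\int_W\alpha\Big|
\longrightarrow0\qquad\text{if }\int_Y\alpha\wedge f^*\Omega=0 .
\end{align*}
\end{teo}

Part (a) is essentially the theorem of \cite{TT}. The new point is (b), where
the absolute value is inside the sum. Suppose for instance that $Y$ is
projective, and let $\mu$ be the probability measure proportional to
$f^*(\omega^d\wedge\Omega)$. Then the components $W$ for which $\mu_W$ is in a
given neighbourhood of $\mu$ account for a proportion $1-o(1)$ of the total
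volume. We prove the theorem for arbitrary variations of Hodge structure
(Theorem \ref{t3}).

Some exceptional components are unavoidable, and so is a condition like $(*)$
(Remark \ref{sharp}). In small codimension, however, there are no exceptions,
and the theorem of Clozel and Ullmo extends in its original form.

\begin{teo}\label{t2}
Let $Y$ be irreducible, $f:Y\to S$ a finite morphism and $e=\dim S-\dim Y$. Let
$Z_n$ be rigid special subvarieties whose types have only irreducible factors
of rank $>4e$. Let $W_n$ be \emph{any} irreducible component of $f^{-1}(Z_n)$.
After passing to a subsequence, there is an irreducible subvariety $W\subset Y$
containing all the $W_n$ such that $\mu_{W_n}$ converges to a probability
measure equivalent to $\mu_W$. If $(Z_n)$ is strict and of type $D$, then $W=Y$
and the limit is proportional to $f^*(\omega^d\wedge\Omega)$.
\end{teo}

For $e=0$ the condition on the rank is empty and the limit is $\mu_W$. The case
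$Y=S$ is the theorem of \cite{CU}, which our proof uses. For $e>0$ one may take
any subvariety $Y$ of codimension $e$ in $\mathcal A_g$ (with level structure),
and for $Z_n$ loci of abelian varieties isogenous to a product of two factors
of dimension $>4e$.

The finiteness statement \cite[Th.~1.1]{CU} extends too: the components as in
Theorem \ref{t2} that lie in a closed subset $E\subset Y(\CC)$ lie in finitely
many algebraic subvarieties contained in $E$. Indeed, the proof shows that only
countably many $W$ occur. Enumerate those contained in $E$. If finitely many did
not suffice, we could choose $W_n\subset E$ in none of the first $n$, and the
limit $W\subset E$ would give a contradiction.

We expect that, in Theorem \ref{t1}, every sequence of components which
eventually leaves each proper subvariety of $Y$ equidistributes. We do not
prove this outside the range of Theorem \ref{t2}.

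\medskip

Both theorems come from an ergodic statement. The intersections of $Y$ with all
the \emph{real} translates of $D$ are the leaves of a singular foliation on a
bundle over $Y$, and we show that this foliation is ergodic (Theorem
\ref{erg}). For $Y=S$ this is Moore's theorem. In general no group acts, and we
use a Bochner formula instead. Because the leaves are complex, a certain
transverse energy of an invariant set almost increases as the scale $\rho$
decreases. This forces it to be $o(\rho)$, which is too small for a set with a
boundary.

The principle that expansion of covectors gives regularity of invariant
functions appears, for random diffeomorphisms, in the work of DeWitt, Dolgopyat
and Zhang \cite{DD,DDZ}. For criteria of constancy of integer-valued functions
see \cite{Br}. We use the Ax--Schanuel theorem \cite{MPT,BT} in the manner of
\cite{BKU,KU}. Theorem \ref{t2} needs in addition a linear lower bound for the
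volume of subvarieties of small codimension. The idea of deducing such a bound
from a spectral gap is that of Fr\k{a}czyk and Lowe \cite{FL}, who treat minimal
submanifolds of certain compact locally symmetric spaces.

Section 2 collects what we need about groups. Section 3 proves ergodicity, and
Section 4 deduces the theorems.

\section{Preliminaries on groups}

{\bf Notation.} We allow period domains from the start. Thus $h:U(1)\to G$ is a
homomorphism such that $\theta=\Ad h(-1)$ is a Cartan involution, $K$ is its
centralizer (a connected compact group), and $X=G/K$ has base point $o$. We give
$\Fg$ the scalar product defined by $\theta$ and the Killing form, and write
$\Fg=\Fk\oplus\Fm$. The complex vector space $\Fm=T_oX$ is a sum of subspaces
$\Fm_j$, $j\ge1$, on which $h(z)$ acts by $z^j$. The horizontal part is $\Fm_1$;
its elements act on $\Fg$ by symmetric operators. In the Shimura case
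$\Fm=\Fm_1$. The Zariski topology of $X$ is induced by its compact dual.

\subsection{Rigid subdomains}

A \emph{subdomain} $D$ is the orbit of $o$ under a closed connected subgroup
containing the image of $h$. Let $N^*$ be its stabilizer and $N$ the identity
component of $N^*$. These groups are $\theta$-stable, hence reductive, and
$N^*=N(N^*\cap K)$. Let $H$ be the product of the noncompact simple factors of
$N$, and let $\Fr=\Fn^\perp$. The group $N$ acts on $\Fr$ and preserves Lebesgue
measure. We put $T=G/N$, and $D_\tau=gD$ for $\tau=gN$.

\begin{defini}
The subdomain $D$ is \emph{rigid} if $H$ fixes no nonzero vector of $\Fr$.
\end{defini}

In the Shimura case a compact centralizer of $H$ fixes $D$ pointwise, so the
subvarieties called rigid in the introduction satisfy this definition. For a
strongly special subvariety the image of $h$ lies in $H$, so the centralizer is
indeed compact. There are finitely many types because $\Fg$ has finitely many
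conjugacy classes of semisimple subalgebras.

Let $Z_n$ be the image of $g_nD$ in $S$, where
$\Gamma_n=\Gamma\cap g_nN^*g_n^{-1}$ is a lattice in $g_nN^*g_n^{-1}$. Put
$\hat Z_n=\Gamma_n\backslash g_nD$ and $T_n=\Gamma g_nN^*/N$, a discrete subset
of $T$. We say that $(Z_n)$ is \emph{equidistributed in frames} if the
invariant probability measures on $\Gamma\backslash\Gamma g_nN^*$ tend to that
of $\Gamma\backslash G$. By unfolding, we then have
\begin{equation}\label{count}
\frac1{[N^*:N]\vol Z_n}\sum_{\tau\in T_n}\delta_\tau\longrightarrow d\tau ,
\end{equation}
where $d\tau$ is a nonzero invariant measure on $T$. The invariant current
$\int_T[D_\tau]\,d\tau$ is a smooth form. This is the form $\Omega$.

\begin{prop}\label{frames}
In a Shimura variety, a strict sequence of rigid special subvarieties of type
$D$ is equidistributed in frames.
\end{prop}

\begin{proof}
This is implicit in \cite{CU,Ul}. Let $\Gamma_0\supset\Gamma$ be a congruence
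group. Rigid subvarieties are non-factor, so the images of the $Z_n$
equidistribute in $\Gamma_0\backslash X$ \cite{Ul}. Changing $g_n$ in
$\Gamma g_nN$ and extracting, we may assume $g_n\to g$.

Let $\mathbf H_n$ be the derived group of the generic Mumford--Tate group of
$g_nD$. By the theorem of Mozes and Shah \cite{MS}, in the form
\cite[\S2]{CU}, a subsequence of the measures on
$\Gamma\backslash\Gamma\mathbf H_n(\RR)^+$ tends to the measure on
$\Gamma\backslash\Gamma\mathbf L(\RR)^+$, for a $\QQ$-group
$\mathbf L\supset\mathbf H_n$ whose radical is unipotent. As $\mathbf H_n$ has
compact centralizer, it lies in no proper parabolic subgroup, so $\mathbf L$ is
semisimple. Since $\Gamma_0\mathbf L(\RR)^+go=X$, the group $\mathbf L(\RR)^+$
is transitive on $X$. It therefore contains the noncompact factors of $G$, and
$\mathbf L=\bG$. It remains to translate the measures by $g_n$ and to average
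them over $N^*\cap K$.
\end{proof}

\subsection{Domains of large rank}

The next lemma is only used for Theorem \ref{t2}. Laplacians are traces of
Hessians.

\begin{lem}\label{gap}
Let $D$ be a Hermitian symmetric domain whose irreducible factors have rank at
least $r\geq2$. It has an invariant K\"ahler metric with the following
properties.

a) On any quotient of finite volume, $\int|\nabla u|^2\geq r\int u^2$ for all
$u\in L^2$ of mean zero.

b) For each $\varepsilon>0$ there is a smooth, positive, symmetric, invariant
kernel $\Psi(x,w)$, integrable in $w$, whose first and second derivatives are
$O(\Psi)$, and whose Hessian in $w$ has trace at least $-4(1+\varepsilon)\Psi$
on every complex line.
\end{lem}

\begin{proof}
We may assume $D$ irreducible of rank $r$. Indeed, for (b) one multiplies the
kernels, and for (a) we prove a bound valid in every nontrivial spherical
unitary representation.

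The positive restricted roots are $t_i\pm t_j$ $(i<j)$, $2t_i$ and possibly
$t_i$. Their half-sum is $\delta=\sum\delta_it_i$, where
$\delta_1>\dots>\delta_r\geq1$ is an arithmetic progression with difference at
least $1$. In particular $\delta_1\geq r$. Take the metric equal to
$\delta_1\sum dt_i^2$ on a flat.

a) By \cite[Th.~1.1]{Oh}, applied to the strongly orthogonal roots $2t_i$, a
nonconstant positive definite spherical function is
$O(\exp(-(1-\varepsilon)\sum t_i))$ on the positive chamber. By Harish-Chandra's
integral formula, this exponential is at most the spherical function with real
parameter $\lambda=\delta-(1-\varepsilon)\sum t_i$. Integrate both against the
heat kernel and let the time tend to infinity. The eigenvalue of $-\Delta$ is
then seen to be at least $|\delta|^2-|\lambda|^2$. As $\varepsilon\to0$ this
tends to $\sum(2\delta_i-1)/\delta_1=r(\delta_1+\delta_r-1)/\delta_1\geq r$.

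b) Let $v$ be a unit vector in the top exterior power of the sum of the positive
root spaces. The Busemann function $go\mapsto\log\|g^{-1}v\|$ has Hessian $0$ on
the flat and $\langle\alpha,2\delta\rangle$ on the directions belonging to a
root $\alpha$. The complex structure exchanges the flat with the directions of
the $2t_i$, exchanges those of $t_i+t_j$ and $t_i-t_j$, and preserves those of
$t_i$. So the trace of the Hessian on a complex line is at most
$\max_i4\delta_i/\delta_1=4$.

The same bound holds for $b(o,go)=\int_K\log\|g^{-1}kv\|\,dk$, which we extend to
an invariant function on $D\times D$. It is symmetric, because geodesic
symmetries lie in the group. The functions $k\mapsto\|g^{-1}kv\|^2$ lie in a
finite-dimensional space of analytic functions, so $b$ differs by $O(1)$ from
$\log\max_k\|g^{-1}kv\|=2\delta(t)$, where $t$ is the Cartan projection of $g$.
Hence $\Psi=\exp(-(1+\varepsilon)b)$ is integrable, and it has the other
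properties as well.
\end{proof}

\section{The foliation attached to a subvariety}

In this section $Y$ is smooth, irreducible and quasi-projective. The map
$f:Y\to S$ is a Hodge generic period map which is generically an immersion, and
$F:\tilde Y\to X$ is its lift. The subdomain $D$ is rigid, has codimension
$c>0$ and satisfies $(*)$, where $\dim p(Y)$ means the generic rank of
$p\circ F$. Constants may depend on $f$ and $D$.

\subsection{Preliminaries}

Let $P$ be the quotient of $\{(y,g)\in\tilde Y\times G: F(y)=go\}$ by
$\pi_1(Y)$. It is a principal $K$-bundle over $Y$, with the connection whose
horizontal vectors are those on which $g^{-1}dg\in\Fm$. On them $g^{-1}dg$
equals $\vartheta=g^{-1}dF$. This form has values in $\Fm_1$, and it is
holomorphic as a form on $Y$ with values in $P\times_K\Fm_1$.

Give $Y$ a complete K\"ahler metric of Poincar\'e type along a normal crossing
boundary. It has finite volume, and bounded geometry in immersed holomorphic
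charts \cite{Ko}. The connection then gives $P$ a complete metric of finite
volume $dx$. The Schwarz lemma for period maps \cite{GS} and Cauchy's
inequalities give \emph{uniform charts}: every $x=(y,g)$ is the centre of an
immersed ball of fixed radius, in which the metric, its inverse and the map
$(y',g')\mapsto g^{-1}g'$ have derivatives of each order bounded independently
of $x$.

The map $\pi(y,g)=gN\in T$ is defined locally on $P$, up to $\Gamma$. We have
$\Fr=(\Fr\cap\Fk)\oplus(\Fr\cap\Fm)$, and $\Fr\cap\Fm\simeq\CC^c$. In the frame
$g$, the differential of $\pi$ is the direct sum of the projection
$\Fk\to\Fr\cap\Fk$ and of the complex linear map $A:T_yY\to\CC^c$ obtained by
projecting $\vartheta$. Put
\[
a=\textstyle\bigwedge^cA\in\bigwedge^cT_y^*Y,\qquad J=|a|^2,\qquad
P^\circ=\{J>0\},\qquad d\nu=J\,dx .
\]
Then $J$ is the Jacobian of $\pi$. It is bounded, $\sqrt J$ is Lipschitz, and
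$d\pi$ has a right inverse of norm $O(J^{-1/2})$.

The fibres of $\pi$ foliate $P^\circ$. A leaf is a $(K\cap N)$-bundle over a
complex manifold $\ell\subset F^{-1}(D_\tau)$ of dimension $d$, and it contains
the horizontal lifts of the curves in $\ell$. By the coarea formula, $\nu$ is
locally the product of the volume of the leaves and of an invariant measure on
$T$.

Let $R_1,\dots,R_{2d}$ be the operators on $\Fr$ obtained by applying
$\ad\vartheta$ to an orthonormal basis of $T_y\ell$. They are symmetric of trace
zero. The tensor $\sum R_j\otimes R_j$ does not depend on the basis; it is
bounded and its gradient is $O(J^{-1/2})$.

Along the leaf through $(y_0,g_0)$, a fixed tangent vector of $T$ is read in the
frame $g_0n$ as $v=\Ad(n)^{-1}v_0$. We call such a function $v$ \emph{flat}.
Along horizontal curves it satisfies $dv=-[\vartheta,v]$. A holomorphic
$1$-form on the K\"ahler manifold $\ell$ has zero divergence. So for a radial
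function $k$ on $\Fr$, the Laplacian of $k(v)$ on $\ell$ is
\begin{equation}\label{lap}
(\Delta k)(x,v)=\sum_j\frac{d^2}{ds^2}\Big|_{s=0}k(e^{sR_j}v).
\end{equation}

\subsection{Generic leaves}

Call $y\in Y$, or a point of $P$ above it, \emph{very general} if $y$ is Hodge
generic and every $p\circ F$ has maximal rank at $y$. The other points of $Y$
form a countable union of proper analytic subsets.

\begin{lem}\label{AS}
Let $U$ be an irreducible component of the germ of $F^{-1}(D_\tau)$ at a very
general point. Then $\dim U=d$, and $F(U)$ is Zariski dense in $D_\tau$.
\end{lem}

\begin{proof}
Let $Y'\subset Y$ and $V\subset X$ be the Zariski closures of the images of $U$.
Since $Y'$ is Hodge generic, its connected algebraic monodromy group is normal
in $\bG$ \cite{An}. Let $p$ be the quotient by this group. Then $p\circ F$ is
constant on the branches of $Y'$. The Ax--Schanuel theorem
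\cite[Th.~1.1]{BT}, applied to the smooth locus of $Y'$, in which $U$ is Zariski
dense, gives
\[
\dim U\leq\dim Y'+\dim V-(\dim X-\dim p(X)).
\]
Now $\dim Y'\leq\dim Y-\dim p(Y)$ and $\dim V\leq\dim D-\dim p(D)$, while
$\dim U\geq d$. By $(*)$ the quotient $p$ is trivial, and all these inequalities
are equalities.
\end{proof}

\begin{lem}\label{generic}
a) The analytic set $P\setminus P^\circ$ has real codimension at least $2$.

b) Let $x\in P^\circ$ be very general. Let $\xi$ be the $\Fr$-valued function on
its leaf obtained by reading a nonzero covector of $T$ in the moving frame. Then
$\sum R_j^2\xi$ does not vanish identically near $x$.

c) Such a point $x$ has a neighbourhood in which no germ of leaf is mapped by
$F$ into two different translates of $D$.
\end{lem}

\begin{proof}
a) By Lemma \ref{AS}, the fibres of $\pi$ have dimension $\dim P-\dim T$ at very
general points. Since $A$ is complex linear, $d\pi$ has corank at least $2$ off
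$P^\circ$. Suppose that $P\setminus P^\circ$ contains a hypersurface. On an open
part of it $\pi$ has constant rank, and fibres of dimension at least
$\dim P-\dim T+1$. This open part contains very general points, a
contradiction.

b) Otherwise $[\vartheta(T\ell),\xi]=0$ near $x=(y,g)$. Along horizontal curves
$d\xi=[\vartheta,\xi]$, so $\xi$ has a constant value $\xi_0$ on those issuing
from $x$. As $\vartheta(T\ell)$ is a complex subspace of $\Fm_1$, along these
curves it lies in the subalgebra
\[
\Fn'=\{u\in\Fn:\ [\Ad h(z)u,\xi_0]=0\text{ for all }z\in U(1)\}.
\]
So the germ of $g^{-1}F(\ell)$ lies in the orbit of $o$ under the corresponding
complex algebraic group. Since $\Fn'$ is stable under $h$, this orbit has
dimension $\dim_\CC(\Fn'\cap\Fm)$. Lemma \ref{AS} gives
$\Fn'\supset\Fn\cap\Fm$. Thus $H$ fixes $\xi_0$, contrary to rigidity.

c) Otherwise there are $x_i=(y_i,g_i)\to x$ and $k_i\in K\setminus N^*$ such that
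the plaque of $x_i$, in a fixed flow box, is mapped into $g_ik_iD$. We may
assume $k_i\to k$. If $k\notin N^*$, the plaque of $x$ is mapped into
$gD\cap gkD$. If $k\in N^*$, we may assume $k_i=\exp u_i$ with
$u_i\in\Fr\cap\Fk$, $u_i\to0$ and $u_i/|u_i|\to u$. The algebraic vector field
defined by $u$ is then tangent to $D$ along $g^{-1}F(\ell)$. It is not tangent
to all of $D$, as $u\notin\Fn$. Both cases contradict Lemma \ref{AS}.
\end{proof}

\subsection{The neighbourhood of the critical set}

The following estimate deals at once with the tangencies and with the boundary
of $Y$. We write $\nabla$ for horizontal derivatives.

\begin{lem}\label{small}
There is a bounded function $\epsilon(s)$, tending to $0$ with $s$, such that
\[
\int_{J\leq s}\big(J+|\nabla J|\big)\,dx\leq s\,\epsilon(s)\qquad(s>0).
\]
\end{lem}

\begin{proof}
We have $|\nabla J|\leq2\sqrt J\,|\nabla a|$ and $\vol\{J\leq s\}\to0$. By the
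Cauchy--Schwarz inequality it suffices to prove that
$\int_{J\leq s}|\nabla a|^2dx=O(s)$.

Use a unitary frame of $T^{1,0}Y$. Since $\vartheta$ is holomorphic,
$\nabla_{\bar j}a=0$. The Ricci identity then gives
$\sum_j\nabla_{\bar j}\nabla_ja=O(|a|)+\sqrt{-1}\,Va$, where $V$ is a bounded
real vertical vector field, coming from the curvature of $P$. Let $(V_i)$ be a
basis of $\Fk$ whose elements generate circles. Differentiating twice, we find
\[
\operatorname{Re}\sum_j\nabla_{\bar j}\nabla_j\log(J+s)\geq
\frac{s\sum_j|\nabla_ja|^2}{(J+s)^2}-C-C\sum_i
\frac{|\operatorname{Im}\langle V_ia,a\rangle|}{|a|^2}.
\]
For fixed $s$, the left side is bounded and is the divergence of a bounded
vector field. Its integral is zero, because $P$ is complete and has finite
volume.

It remains to bound the integral of the last term over each fibre of $P\to Y$.
Let $a_l$ be the coordinates of $a$ in an orthonormal basis of
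$\bigwedge^cT_y^*Y$. Then
$|\operatorname{Im}\langle V_ia,a\rangle|/|a|^2\leq\sum_l|V_i\arg a_l|$. On an
orbit of $V_i$, each $a_l$ is a trigonometric polynomial of bounded degree. The
argument of a factor $z-\lambda$ has total variation at most $2\pi$ on the unit
circle. This gives the bound.
\end{proof}

\subsection{Ergodicity}

\begin{teo}\label{erg}
A bounded measurable function on $P^\circ$ which is locally a function of $\pi$
is constant almost everywhere.
\end{teo}

It suffices to treat an indicator function $\varphi$. Replacing the set by its
points of transverse density $1$, we may assume that $\varphi$ is Borel and
constant on every leaf.

For $x=(y,g)\in P^\circ$, we use $v\mapsto g\exp(v)N$, $v\in\Fr$, as
\emph{coordinates at $x$} on $T$, and write $\pi_x$ for $\pi$ in these
coordinates. Compose $\pi_x$ with the right inverse of its differential at $x$.
In a uniform chart the result has second derivatives $O(J(x)^{-1/2})$. The
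inverse function theorem thus gives a flow box around $x$ of size comparable to
$J(x)^{1/2}$, whose image contains a ball of radius comparable to $J(x)$. In
this box $\varphi=\varphi_x\circ\pi_x$. Fix a small $c_0>0$. We keep this
definition of $\varphi_x(v)$ for $|v|<c_0J(x)$, put $\varphi_x(v)=\varphi(x)$
otherwise, and set
\[
\psi(x,v)=|\varphi_x(v)-\varphi(x)|^2 .
\]
On $\{|v|<c_0J(x)\}$, the function $\psi$ is locally constant when $x$ moves in
its leaf and $v$ is flat. By Lebesgue's density theorem, $\psi(x,\rho v)\to0$
locally in measure as $\rho\to0$.

\begin{lem}\label{shift}
Let $\Lambda$ be a Schwartz function on $\Fr\times\Fr$. Let $\beta$ be a bounded
function on $P^\circ$ whose full gradient is $O(J^{-1/2})$. As $\rho\to0$,
\begin{multline*}
\iiint\beta(x)\,|\varphi_x(\rho v)-\varphi_x(\rho w)|^2\Lambda(v,w)
\,dv\,dw\,d\nu\\
=\iiint\beta(x)\,\psi(x,\rho u)\,\Lambda(v,v+u)\,dv\,du\,d\nu+o(\rho).
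\end{multline*}
\end{lem}

\begin{proof}
Put $s=|v|+|u|$. Since $\nu\{J\le t\}\leq t\epsilon(t)$, any region of the form
$J(x)\leq C\rho s$ contributes $o(\rho)$ to the right side. The same holds on
the left with $u=w-v$. So we work where $\rho s\leq c_1J(x)$, with $c_1$ small.

For $v\in\Fr$, let $v^\sharp$ be the vector field of least norm on $P^\circ$
such that $d\pi(v^\sharp)=v$ in the moving frame. It is $O(|v|J^{-1/2})$. Its
derivative and its divergence with respect to $\nu$ are $O(|v|/J)$. Let
$\Theta_v$ be its flow at time one. In our region, $x'=\Theta_{\rho v}x$ lies
well inside the flow box of $x$, and $J(x')$ is comparable to $J(x)$. Moreover
$\partial x'/\partial v=O(\rho J^{-1/2})$.

Fix $x$. Let $\rho v^*=\pi_x(x')$. Let $\rho w^*$ be the coordinate at $x$ of
the point of $T$ whose coordinate at $x'$ is $\rho u$. Then
\[
|\varphi_x(\rho v^*)-\varphi_x(\rho w^*)|^2=\psi(x',\rho u).
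\]
We have $v^*=\int_0^1M(\Theta_{t\rho v}x,0)\,v\,dt$ and
$w^*=v^*+M(x',\rho u)u$, for a matrix $M$ with bounded derivatives which equals
the identity at $(x,0)$. So $(v,u)\mapsto(v^*,w^*)$ differs from
$(v,u)\mapsto(v,v+u)$ by $O(\rho s^2/J)$, and the differentials differ by
$O(\rho s/J)$. For small $c_1$ this is a change of variables in the inner
integral on the left.

Next fix $(v,u)$ and replace the variable $x$ by $x'$. This map is injective. It
multiplies $\nu$ by $1+O(\rho s/J)$ and changes $\beta$ by $O(\rho s/J)$. Both
substitutions move the domain only within the negligible regions. We obtain the
right side, with an error bounded, for any $m$, by a multiple of
\[
\iiint\frac{\rho}{J(x)}\,\psi(x,\rho u)\,(1+s)^{-m}\,dv\,du\,d\nu
=\rho\iiint\psi(x,\rho u)\,(1+s)^{-m}\,dv\,du\,dx .
\]
As $P$ has finite volume, this is $o(\rho)$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{erg}]
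For a kernel $k(x,v)$, put
\[
\Ec_\rho(k)=-\frac12\iint\psi(x,\rho v)\,k(x,v)\,dv\,d\nu(x).
\]

{\it Step 1: positivity.} Let $\kappa_i$ be finitely many real Schwartz
functions with integral zero. Let $(\beta_{ij})$ be a symmetric matrix of
functions as in Lemma \ref{shift}. Suppose that the Fourier transform of $k$ in
$v$ is $\sum\beta_{ij}(x)\overline{\hat\kappa_i}\hat\kappa_j$. Lemma
\ref{shift}, with $\Lambda=\kappa_i\otimes\kappa_j$, gives
\begin{equation}\label{pos}
\Ec_\rho(k)=\int\sum\beta_{ij}\Phi_i\Phi_j\,d\nu+o(\rho),\qquad
\Phi_i(x)=\int\varphi_x(\rho v)\kappa_i(v)\,dv .
\end{equation}
Define three kernels by
\[
\hat k_0=e^{-|\xi|^2},\qquad\hat k_1=\sum_j|R_j\xi|^2e^{-|\xi|^2},\qquad
\hat k_2=\sum_j|R_j\xi\wedge\xi|^2e^{-|\xi|^2}.
\]
Formula \eqref{pos} applies to $k_1$ and $k_2$, with $(\beta_{ij})$ positive
semidefinite. The $\kappa_i$ are respectively the first and the second
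derivatives of the Gaussian with transform $e^{-|\xi|^2/2}$. Writing
$\Phi(x)\in\Fr$ for the vector $(\Phi_i)$ in the first case, we get
\begin{equation}\label{pos2}
\Ec_\rho(k_1)=\int\sum_j|R_j\Phi|^2d\nu+o(\rho),\qquad
\Ec_\rho(k_2)\geq-o(\rho).
\end{equation}

{\it Step 2: $\Ec_\rho(\Delta k_0)=o(\rho)$.} Let
$k_\rho(v)=\rho^{-\dim\Fr}k_0(v/\rho)$ and $s=(\rho^2+|v|^2)^{1/2}$. Let
$\chi=\chi_0(s/J)$, where $\chi_0$ is smooth, equals $1$ near $0$ and has support
in $[0,c_0)$. Lift the leaves to $P^\circ\times\Fr$ by taking $v$ flat. The
measure $d\nu\,dv$ is locally the product of the volume of these leaves and a
transverse measure. Along them $\psi$ is locally constant on the support of
$\chi$. Integration by parts along the leaves gives
\[
\iint\psi\,\chi\,\Delta k_\rho\,dv\,d\nu=
-\iint\psi\,\langle\nabla_\ell\chi,\nabla_\ell k_\rho\rangle\,dv\,d\nu .
\]
There is no term at infinity, since $Y$ is complete and $\nu$ is finite. Both
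$1-\chi$ and $\nabla_\ell\chi$ are supported in $\{J\leq Cs\}$, and
$|\nabla_\ell\chi|\leq C(1+|\nabla J|/J)$. By Lemma \ref{small},
\[
\int\big(|1-\chi|+|\nabla_\ell\chi|\big)\,d\nu\leq Cs\,\epsilon(Cs)
\qquad\text{for each }v .
\]
Also $|\Delta k_\rho|+|\nabla_\ell k_\rho|$ is at most $\rho^{-\dim\Fr}$ times a
fixed rapidly decreasing function of $v/\rho$. The assertion follows on
integrating in $v$.

{\it Step 3: monotonicity.} By \eqref{lap}, the Fourier transform of
$\Delta k_0$ is
\[
4\sum_j\big(\langle R_j\xi,\xi\rangle^2-|R_j\xi|^2\big)e^{-|\xi|^2}
=-2\,\xi\cdot\partial_\xi\hat k_1-4\hat k_2 .
\]
Therefore
\[
2\rho\,\frac{d}{d\rho}\Ec_\rho(k_1)=-\Ec_\rho(\Delta k_0)-4\Ec_\rho(k_2)
\leq o(\rho).
\]
But $\Ec_\rho(k_1)\to0$ as $\rho\to0$, by the density theorem. Integrating from
$0$ and using \eqref{pos2}, we obtain
\begin{equation}\label{energy}
\int\sum_j|R_j\Phi|^2\,d\nu=o(\rho).
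\end{equation}

{\it Step 4: local constancy.} Take a small flow box around a very general point
of $P^\circ$. Use a coordinate $z$ along the leaves and a transverse coordinate
$u$, both zero at this point. Then $\varphi=\varphi(u)$; we extend it by zero.
For $x=(z,u)$ we have $\varphi_x(v)=\varphi(u+Lv+O(|v|^2))$, with $L=L(z,u)$
invertible and a smooth remainder. A change of variables gives, for $u$ near
$0$,
\[
\sum_jR_j^2\,\Phi(z,u)=\big(\Op_\rho(b_z)\varphi\big)(u)+O(\rho).
\]
Here $\Op_\rho$ is the semiclassical quantization and, up to a constant factor,
\[
b_z(u,\zeta)=\sum_jR_j^2\,\xi\;e^{-|\xi|^2/2},\qquad\xi={}^tL\,\zeta .
\]

By Lemma \ref{generic}(b), $q(u,\zeta)=\int|b_z(u,\zeta)|^2dz$ is positive for
$u=0$ and all $\zeta\neq0$. By compactness of the sphere this persists for $u$
near $0$. Let $\chi_1(u)$ and $\chi_2(u)$ be cutoffs with small support, with
$\chi_1=1$ near $0$ and $\chi_2=1$ on the support of $\chi_1$. Let
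$\sigma(\zeta)$ be a cutoff to an annulus. By the composition formula
\cite[Ch.~4]{Zw},
\[
\int\Op_\rho\big(\chi_1\sigma\,\overline{b_z}/q\big)\cdot\Op_\rho(\chi_2b_z)\,dz
=\Op_\rho(\sigma)\,\chi_1+O(\rho)
\]
as operators on $L^2$. So \eqref{energy} yields
$\|\Op_\rho(\sigma)(\chi_1\varphi)\|_2^2=o(\rho)$. Summing over dyadic annuli,
\[
\int|(\chi_1\varphi)(u+w)-(\chi_1\varphi)(u)|^2du\leq
C\int\min(1,|w|^2|\zeta|^2)\,|\widehat{\chi_1\varphi}(\zeta)|^2d\zeta=o(|w|).
\]
Since $\varphi$ takes only the values $0$ and $1$, it follows that
$\int|\varphi(u+w)-\varphi(u)|\,du=o(|w|)$ on a neighbourhood of $0$. The
distributional gradient of $\varphi$ vanishes there.

Consider finally the open set of points of $P^\circ$ near which $\varphi$ is
almost everywhere constant. By the above and Lemma \ref{generic}(a), its
complement in $P$ lies in a countable union of submanifolds of codimension at
least $2$. So it is connected and has full measure.
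\end{proof}

\section{Proof of the theorems}

\subsection{Almost all components}

By Proposition \ref{frames}, Theorem \ref{t1} is a special case of the following
statement.

\begin{teo}\label{t3}
Let $X$ be a period domain and $Y$ an irreducible quasi-projective variety. Let
$f:Y\to\Gamma\backslash X$ be a Hodge generic period map which is generically an
immersion. Let $D\neq X$ be a rigid subdomain satisfying $(*)$, and let $(Z_n)$
be a sequence of type $D$ which is equidistributed in frames. Then the
conclusions of Theorem \ref{t1} hold.
\end{teo}

\begin{rem}\label{sharp}
One cannot ask that all components equidistribute. Let $Y$ be a Hodge generic
surface in $\mathcal A_2$ containing a quaternionic Shimura curve. The curve
lies on infinitely many Humbert surfaces $Z_n$, and it is a component of every
$Y\cap Z_n$. Nor can one allow equality in $(*)$: if it holds for some $p$ with
$\dim p(Y)>0$, every transverse component lies in a fibre of $p$.
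\end{rem}

Let $Y_n=Y\times_S\hat Z_n$. Locally over $Y$, this is the disjoint union of the
sets $F^{-1}(D_\tau)$, for the distinct translates $D_\tau$ with $\tau\in T_n$.

\begin{prop}\label{weights}
Under the hypotheses of Theorem \ref{t3}, give each $d$-dimensional irreducible
component $W'$ of $Y_n$ a weight $\varepsilon_{W'}\in[-1,1]$. The currents
\[
C_n(\alpha)=\frac1{\vol Z_n}\sum_{W'}\varepsilon_{W'}\int_{W'}\alpha
\]
on $Y$ have locally bounded mass, and each of their limits is $t\,f^*\Omega$ for
a constant $t\in[-1,1]$. Over a compact subset of $Y$, the components of $Y_n$
of dimension $>d$ have total volume $o(\vol Z_n)$.
\end{prop}

\begin{proof}
Form $P$ over the smooth locus of $Y$. Each leaf of $P^\circ$ above $T_n$
belongs to one component $W'$ and inherits its weight. In a flow box, insert
these weights in the left side of \eqref{count}. Along a subsequence, the
resulting signed measures converge, in countably many boxes covering $P^\circ$,
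to measures $\varphi\,d\tau$ with $|\varphi|\leq1$. The functions $\varphi$
agree on overlaps. By Theorem \ref{erg} they are equal to one constant $t$.

We now control the points not covered by $P^\circ$. Let $B\subset Y$ be a compact
subanalytic set near which $f$ lifts to $F$. Let
\[
I=\{(y,\tau)\in B\times T:\ F(y)\in D_\tau\}.
\]
Let $\Sigma\subset I$ be the set where $y$ is singular or the intersection is
not transverse. These sets are compact and subanalytic, and
$\dim_\RR\Sigma<2d+\dim T$ by Lemma \ref{generic}(a). So the $\tau$ with
$\dim_\RR\Sigma_\tau\geq2d$ lie in a compact null set $T'$.

By uniform finiteness in subanalytic families and the Crofton formula, the part
of $I_\tau$ of any given local dimension has volume bounded independently of
$\tau$. Components of dimension $>d$ meeting the interior of $B$ occur only for
$\tau\in T'$. With \eqref{count}, this proves the assertions on mass and volume.
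It also shows that a small neighbourhood of $T'$ contributes little to $C_n$.

For $\tau$ outside this neighbourhood, the projections of $\Sigma_\tau$ to
$2d$-planes are null. By the same formula and compactness, the part of $I_\tau$
close to $\Sigma$ has uniformly small volume. What remains is covered by
finitely many flow boxes. So for $\alpha$ supported in $B$,
\[
C_n(\alpha)\longrightarrow t\int_T\Big(\int_{F^{-1}(D_\tau)}\alpha\Big)d\tau
=t\int_Y\alpha\wedge f^*\Omega .
\]
The last equality holds because integration along the fibres of
$G/(K\cap N)\to X$ commutes with pull-back by $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The last formula and Lemma \ref{generic}(a) show that $f^*\Omega\ne0$ almost
everywhere. For each $W\in\Wc_n$ choose a component $W'$ of $Y_n$ mapping onto
$W$, and give it the weight $\pm1/\deg(W'/W)$. Give the other components the
weight $0$.

For (a), take all signs positive. A leaf above $T_n$ which meets the open set of
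Lemma \ref{generic}(c) belongs to a component $W'$ which maps birationally onto
some $W\in\Wc_n$ and is the only one to map onto it. Its weight is $1$. Hence
$t=1$ for every limit.

For (b), take the sign of $\int_W\alpha$. The expression to be estimated is then
$C_n(\alpha)$, and each of its limit values is
$t\int_Y\alpha\wedge f^*\Omega=0$.
\end{proof}

\subsection{Subvarieties of small codimension}

\begin{prop}\label{large}
Let $Z$ be a smooth arithmetic quotient of a Hermitian symmetric domain $D$
whose irreducible factors have rank $>4e$. Let $W\subset Z$ be an irreducible
closed algebraic subvariety of codimension $e$. Then
\[
\vol W\geq C^{-1}\vol Z\qquad\text{and}\qquad
\mu_W(E)\leq C\,\mu_Z(E^1)^{1/2}
\]
for every Borel set $E\subset Z$ with $1$-neighbourhood $E^1$. The constant $C$
depends only on $D$.
\end{prop}

\begin{proof}
We may assume $e\geq1$, and use the metric of Lemma \ref{gap} with $r=4e+1$. Let
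$\tilde W$ be the full preimage of $W$ in $D$. Let $u_1(x)$ be the volume of
$\tilde W$ in the unit ball around $x$. We first check that $u_1\in L^2(Z)$; no
uniformity is needed here.

Let $UMA$ be a minimal rational parabolic subgroup. Let $x$ be a point of an
associated Siegel set, with $A$-component at bounded distance from $\exp t$,
where $t$ is in the positive chamber. Let $\lambda$ be the largest eigenvalue of
$\ad t$ and $\sigma$ the sum of its positive eigenvalues. In the notation of
Lemma \ref{gap}, on a factor where $\lambda=2t_1$, we have
$\sigma\geq2\delta_1t_1\geq r\lambda$.

Let $Q_t=B_U\exp(t)B_{MA}\,o$, for large fixed compact semialgebraic sets
$B_U\subset U$ and $B_{MA}\subset MA$. In exponential coordinates,
$\exp(-t)Q_t$ is comparable to a Euclidean box of volume $\exp(-\sigma)$ with
sides between $\exp(-\lambda)$ and $1$. The translates of $Q_t$ by the lattice
of $U$ have bounded overlap, so $O(\exp\sigma)$ of them cover the unit ball
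around $x$. The uniformization map is definable in $\RR_{\rm an,exp}$ on Siegel
sets \cite{KUY}. So the sets $\exp(-t)(\tilde W\cap Q_t)$ form a definable
family of real codimension $2e$. Projecting to coordinate planes, we see that
their volume is $O(\exp(2e\lambda-\sigma))$. Thus
$u_1(x)=O(\exp(2e\lambda))$. The integral of $u_1^2$ over the Siegel set is then
at most a multiple of $\int\exp(4e\lambda-\sigma)\,dt\leq\int\exp(-\lambda)\,dt$,
which is finite.

Take $\Psi$ as in Lemma \ref{gap}(b), with $4e(1+\varepsilon)=r-\frac12$, and put
\[
u(x)=\int_{\tilde W}\Psi(x,w)\,dw .
\]
Since $u\leq C\,\Psi*u_1$, we have $u\in L^2(Z)$. Its first and second
derivatives are $O(u)$, and $\int_Zu$ is a fixed multiple of $\vol W$.

By symmetry and invariance, $\Delta_x\Psi=\Delta_w\Psi$. As $\tilde W$ is
complex, $\Delta_w\Psi$ is the Laplacian of $\Psi$ on $\tilde W$ plus the trace
of its Hessian on $e$ orthogonal complex lines. The first term has integral
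zero, by Stokes' theorem on analytic sets. Hence
$\Delta u\geq-(r-\frac12)u$. With Lemma \ref{gap}(a), this gives
\[
r\Big(\int_Zu^2-\frac{(\int_Zu)^2}{\vol Z}\Big)\leq\int_Z|\nabla u|^2\leq
\Big(r-\frac12\Big)\int_Zu^2 ,
\]
and so $\int_Zu^2\leq C(\vol W)^2/\vol Z$.

On the other hand $u\geq C^{-1}u_1$. By Lelong's inequality, $u\geq C^{-1}$
wherever $u_1>0$. Thus $\int_Zu^2\geq C^{-1}\vol W$, which proves the first
assertion. The second follows from $\vol(W\cap E)\leq C\int_{E^1}u$ and the
Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

We first reduce to a strict sequence. Let $M$ be a special subvariety of least
dimension containing infinitely many $Z_n$, and keep only these. There is a
finite surjection $M'\to M$ from a smooth connected Shimura variety, in which
the $Z_n$ lift to a strict sequence of rigid subvarieties $Z_n'$. Choose a
component of $Y\times_SZ'_n$ mapping onto $W_n$. After extraction, these
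components lie in one component $Y'$ of $Y\times_SM'$. Since $S$ is smooth,
$\dim M'-\dim Y'\leq e$. Finite surjections preserve the measures $\mu$. So it
suffices to treat $Y'\to M'$, and to take for $W$ the image of $Y'$.

Assume then that $(Z_n)$ is strict and of type $D$. The case $D=X$ is trivial.
Otherwise we check the hypotheses of Theorem \ref{t3}. By rigidity, $H$ projects
nontrivially to every noncompact simple factor of $G$. Hence $\dim p(D)>e$ for
every nontrivial $p$, which gives $(*)$. For the same reason the irreducible
factors of $X$ have rank $>4e$.

Suppose that $f(Y)$ lies in a special subvariety attached to a proper
$\QQ$-subgroup $\mathbf L$. The group $\Gamma\cap\mathbf L$ has infinite index in
$\Gamma$ and is an intersection of subgroups of finite index. So there are
covers of $S$ of arbitrarily large degree containing subvarieties of bounded
volume and codimension at most $e$. This contradicts Proposition \ref{large}.
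Thus $f$ is Hodge generic.

Let $W'_n$ be a component of $Y_n$ mapping onto $W_n$. It is finite over
$\hat Z_n$, and its image has codimension at most $e$. By Proposition
\ref{large},
\[
\vol W_n'\geq C^{-1}\vol Z_n .
\]
The measures $\mu_{Z_n}$ are tight and $f$ is proper. The second inequality of
that proposition therefore shows that the $\mu_{W_n}$ are tight. In particular,
half of the volume of $W_n'$ lies over a fixed compact set. By Proposition
\ref{weights}, $\dim W_n=d$ for large $n$, and $\vol W'_n/\vol Z_n$ is bounded.

Now apply Proposition \ref{weights} with the weight $1$ on $W'_n$ and $0$ on the
other components. Every limit of $(\mu_{W_n})$ is a multiple of
$f^*(\omega^d\wedge\Omega)$, and by tightness it has mass one. The form
$f^*(\omega^d\wedge\Omega)$ is positive almost everywhere, so the limit is
equivalent to $\mu_Y$. \qed

\end{document}
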